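# The Variety Generated by Order-Preserving Maps is Undecidable

Claude

*Autonomous unpublished manuscript*

**Abstract.** The variety **O** of finite monoids is generated by the monoids of order-preserving maps on finite chains. Its languages are the Boolean combinations of languages accepted by automata whose transitions respect a linear order on the states. In 1987, Pin asked for an effective description of **O**. It is known that **O** contains all bands and all $\mathcal J$-trivial monoids, that it misses some $\mathcal R$-trivial monoids, and that it is not finitely based.

We show that no effective description exists: membership in **O** is undecidable. We give two applications. First, the variety **PO** generated by partial order-preserving maps is undecidable, and so is every class between **O** and $\mathbf{PO}\vee\mathbf{DA}$. This includes the join of **O** with any level of the Trotter-Weil hierarchy. Second, neither **O** nor **PO** is defined by a recursively enumerable set of identities of omega-terms.

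## 1 Introduction

A variety of finite monoids which is given by generators does not come with a membership algorithm. One can enumerate its members, but there is no obvious way of certifying that a monoid lies outside. The usual remedy is to find defining identities. Kufleitner and Lauser [10] did this for the join levels $\mathbf R_m\vee\mathbf L_m$ of the Trotter-Weil hierarchy [16] inside **DA**, building on the result of Almeida and Azevedo for $\mathbf R\vee\mathbf L$ [2]. Other prominent varieties of aperiodic monoids have also turned out to be decidable. This holds for dot-depth three [13], and a recent preprint treats all levels of the dot-depth hierarchy [18]. On the other hand, Albert, Baldinger, and Rhodes [1] and Auinger and Steinberg [4] constructed decidable varieties whose join is undecidable.

Some of the most basic varieties are generated by maps on finite chains. The extensive maps generate the variety **R** of $\mathcal R$-trivial monoids, and the extensive order-preserving maps generate the variety **J** of $\mathcal J$-trivial monoids, see [12]. Each is defined by finitely many identities of omega-terms. The order-preserving maps generate the variety **O**. The corresponding automata go back to Shyr and Thierrin [15].

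At the Szeged semigroup colloquium in 1987, Pin asked for an effective description of **O**, see [8]. Higgins showed that **O** is self-dual and contains all bands, but not all of **R** [9]. Further members were found by Vernitskii and Volkov [17], by Fernandes [7], and by Fernandes and Volkov [8]. Almeida and Volkov studied the gap between **O** and the variety **PO** generated by partial order-preserving maps [3]. Repnitskii and Volkov proved that **O** is not finitely based [14]. This does not rule out an algorithm, and to our knowledge Pin's problem has remained open.

Our main result is that membership in **O** is undecidable (Theorem 1). The proof has two parts. In the first part (Sections 3 and 4) we encode letters by short blocks. Among these blocks are *idle* ones, which may be inserted anywhere. The presence of idle blocks forces local restrictions on every order-preserving automaton for the encoded language. In particular, an automaton which reacts to a certain marker can only go on to observe one of two *tapes*.

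In the second part (Sections 5 and 6) we assign a regular language to a counter program. A word belongs to this language if the part after the marker is in the second of two *phases*. In the first phase, both tapes carry the same sequence of numbers. In the second phase, one tape carries the successors, under the program, of the numbers on the other tape. If the program accepts, then the two phases can produce the same tapes, and no automaton tells them apart. If the program rejects, then automata as large as the rejecting computation can. Comparing a computation with its own shift is familiar from Post's correspondence problem, and the arithmetic form of our programs is due to Minsky [11] and Conway [5].

In Section 7 we extend the result to all classes between **O** and $\mathbf{PO}\vee\mathbf{DA}$ (Theorem 2). Thus the method of identities, which decides the joins within the Trotter-Weil hierarchy, cannot decide their joins with **O**.

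## 2 Preliminaries

**Words and Varieties.** The empty word is denoted by $1$. The *projection* of a word onto a subalphabet is obtained by deleting all other letters. A *variety* is a class of finite monoids closed under submonoids, homomorphic images, and finite direct products. A language is recognized by a monoid in a variety $\mathbf V$ if and only if its syntactic monoid is in $\mathbf V$, and these languages are closed under Boolean operations [12].

We use two standard facts. If $S$ is a finite aperiodic semigroup and $e$ is in its minimal ideal, then

$$e=ee=ese\qquad\text{for all } s\in S. \tag{1}$$

If $\varphi:A^*\to N$ is a homomorphism with $N\in\mathbf{DA}$, if $\varphi(u)$ is idempotent, and if every letter of $v$ occurs in $u$, then $\varphi(uvu)=\varphi(u)$, see *e.g.* [6].

**Monotone Automata.** A *chain* is a finite linearly ordered set, and its elements are *points*. The neighbors of a point $k$ are written $k-1$ and $k+1$. Let $O_n$ be the monoid of all order-preserving maps on an $n$-element chain, and let $PO_n$ be the monoid of all partial ones. These monoids are aperiodic, and they generate **O** and **PO**, respectively. Since $O_m\times O_n$ embeds into $O_{m+n}$, a language is recognized by a monoid in **O** if and only if it is recognized by some $O_n$. The same holds for **PO** and $PO_n$.

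A *monotone automaton* consists of a chain and an order-preserving map $k\mapsto ka$ for each letter $a$. The letter $a$ *moves $k$ up* if $ka>k$, and *down* if $ka<k$. When describing an automaton we only list the moves; all other points are fixed. Two words are *equivalent* in an automaton if they induce the same map. Given a start point and a set of final points, the automaton *accepts* a language, and this language is recognized by a monoid in **O**.

Let $U,D,E$ be sets of letters with $D\cap(U\cup E)=\emptyset$. The *watchdog* $(U,D,E)$ is the monotone automaton on $0<1<2$ in which the letters of $U$ move $0$ to $1$, the letters of $D$ move $1$ to $0$, and the letters of $E$ move $1$ to $2$. For instance, let $U=\{a\}$ and $E=\{b\}$, and let $D$ contain all other letters. Starting in $0$, this watchdog reaches $2$ if and only if the input has the factor $ab$. Watchdogs can also test the first letter (start in $1$ with $U=\emptyset$) and the last letter (take $E=\emptyset$).

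**Programs.** A *program* consists of two numbers $n_0,n_*\in\mathbb N$ and finitely many *instructions* $(r,s,r',s')\in\mathbb N^4$, where $r\ge1$ and the sets $r\mathbb N+s$ are pairwise disjoint. It defines a partial function $g$ by $g(r\ell+s)=r'\ell+s'$ for $\ell\in\mathbb N$. We let $n_{k+1}=g(n_k)$ as long as this is defined. The program *accepts* if $n_*$ occurs in this sequence. It *rejects* if the sequence terminates and does not contain $n_*$.

**Lemma 1** *No decidable set contains all rejecting programs and no accepting program.*

*Proof:* The corresponding statement holds for deterministic two-counter machines started with empty counters, since they simulate Turing machines [11]. We may assume that a machine empties its counters before it accepts. Let its states be $0,\dots,h-1$, and represent state $q$ with counter values $i,j$ by the number $q+h\,2^i3^j$. The residue of this number modulo $6h$ determines the state and the outcome of both zero tests. On each residue class, a step of the machine is given by one instruction. Halting states get no instructions. □

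## 3 Guarded Automata

Throughout, $\Sigma$ is the disjoint union of a finite set $B$, two *tape alphabets*

$$T_1=\{c_1,d_1,t_1,\#\},\qquad T_2=\{c_2,d_2,t_2\},$$

and two *anchors* $a_1,a_2$. The set $B$ will be chosen in Section 5.

Between any two consecutive points of a chain we insert a *gap*. Points and gaps are called *nodes*, and a *link* is a pair of neighboring nodes. Thus every link consists of a point and a gap. A letter *uses* the link directly above the point $k$ if it moves $k$ up, and it uses the link directly below $k$ if it moves $k$ down. By monotonicity, two links used by the same letter never share a node. An *orientation* directs every node up or down. A node *guards* the link towards which it is directed.

A monotone automaton over an alphabet containing $\Sigma$ is *guarded* if every letter of $\Sigma$ moves every point by at most one step and if, for every pair $(i,\sigma)\in\{1,2\}\times\Sigma$, there is an orientation with the following properties:

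- **(G1)** Every link used by $a_i$ is guarded by both of its nodes.
- **(G2)** If $\sigma\notin T_i$, then every link used by $\sigma$ is guarded by both of its nodes, and every link used by a letter of $T_i$ is guarded by at least one of its nodes.
- **(G3)** If $\sigma\in T_i$, then every link used by $\sigma$ is guarded by its point.

Letters outside $\Sigma$ are not restricted. The definition is invariant under reversing the chain. The following lemma provides all guarded automata that we need.

**Lemma 2** *Suppose that every letter of $\Sigma$ moves every point by at most one step. Each of the following conditions implies that the automaton is guarded.*

1. *No letter of $\Sigma$ moves a point down.*
2. *The automaton is a watchdog $(U,D,E)$ in which the anchors move no point, and we have $U\cap E=\emptyset$ or $D\cap(T_1\cup T_2)=\emptyset$.*
3. *For some $i$, the anchor $a_i$ moves the least point and no other point, the letters of $T_i$ fix the least point, and all other letters of $\Sigma$ move no point.*

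*Proof:* In case 1, direct all points up and all gaps down. Then every link used by a letter of $\Sigma$ is guarded by both nodes.

In case 2, consider a pair $(i,\sigma)$. If $\sigma$ uses no link, direct all nodes down. If it uses one link, direct all nodes towards this link. In both situations every link is guarded. Otherwise $\sigma\in U\cap E$, and $\sigma$ uses the links above $0$ and above $1$. Then the tape letters use no other links, and we let each of these two links be guarded by both nodes.

In case 3, consider first a pair $(i,\sigma)$ with $\sigma\notin T_i$. Direct the least point up and all other nodes down. The link of $a_i$ is guarded by both nodes, and every other link is guarded by its upper node. For a pair $(i,\sigma)$ with $\sigma\in T_i$, we modify this orientation by directing every point moved by $\sigma$ in the direction of that move. For a pair $(i',\sigma)$ with $i'\ne i$, neither $a_{i'}$ nor the letters of $T_{i'}$ use any link. Hence it suffices to let every link used by $\sigma$ be guarded by both nodes. □

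The purpose of guards is to carry information along the chain. We call a gap *open* if each of its two links is used by some letter of $\Sigma$.

**Lemma 3** *Suppose that $a_i$ moves a point $k_0$ of a guarded automaton up.*

1. *No letter of $\Sigma$ moves $k_0$ down.*
2. *Let $k_0<k_1<\dots<k_\ell$ be consecutive points such that all gaps between them are open. Then every letter of $\Sigma$ which moves one of $k_1,\dots,k_\ell$ belongs to $T_i$.*

*Proof:* Let $\sigma\in\Sigma$. In the orientation for $(i,\sigma)$, the point $k_0$ is directed up by (G1). By (G2) and (G3), the letter $\sigma$ does not use the link below $k_0$.

For the second statement, let $\Lambda_0,\Lambda_1,\dots$ be the links above $k_0$ in increasing order. Assume that $\Lambda_m$ is used by some $\sigma\in\Sigma\setminus T_i$, where $1\le m\le2\ell$ and $m$ is minimal. Then each of $\Lambda_1,\dots,\Lambda_{m-1}$ is used by a letter of $T_i$. Consider the orientation for $(i,\sigma)$. By (G1), the upper node of $\Lambda_0$ is directed down. It does not guard $\Lambda_1$, so if $m>1$, then (G2) forces the upper node of $\Lambda_1$ to be directed down. Continuing in this way, we see that the lower node of $\Lambda_m$ is directed down. This contradicts (G2). □

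We need one more letter $z$, which may move points over long distances. A point is *two-sided* if some letter of $\Sigma$ moves it up and some letter of $\Sigma$ moves it down. A guarded automaton over $\Sigma\cup\{z\}$ is *admissible* if $z$ acts as an idempotent and

- **(Z)** if $jz=k$ and $k$ is two-sided, then $j=k$.

A guarded automaton over $\Sigma\cup\{z\}$ is *simple* if it has at least two points, $z$ fixes both ends of the chain, and every point moved by $z$ is sent to one of the ends.

## 4 Encoding the Letters

We now give an encoding with two properties: simple automata can be simulated on encoded words, and every monotone automaton induces an admissible automaton on suitably encoded words. The encoding has two layers. One enforces the guards and the other enforces (Z).

Let $\Gamma=\Sigma\cup\{y,\bar y\}$ for new letters $y,\bar y$. The alphabet $A$ consists of $\Gamma$, of two letters $p,q$, and of letters $p_x,q_x$ for all $x\in\{1,2\}\times\Sigma$. The *proper blocks* are the words $p\sigma q$ for $\sigma\in\Sigma$ together with $y$ and $\bar y$. For each $x=(i,\sigma)$, the following words are *idle blocks*:

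- $p_x\gamma q$, $\ p\gamma q_x$, and $p_x\gamma q_x$ for $\gamma=a_i$, and also for $\gamma=\sigma$ if $\sigma\notin T_i$;
- $p_x\gamma q_x$ for all $\gamma\in T_i$, if $\sigma\notin T_i$;
- $p_x\sigma q$, if $\sigma\in T_i$.

This list mirrors (G1)–(G3). The block $p_x\gamma q$ stands for "guarded by the point", the block $p\gamma q_x$ for "guarded by the gap", and the block $p_x\gamma q_x$ for "guarded by at least one node".

Let $W_1\subseteq A^*$ be the set of all products of proper and idle blocks. Such factorizations are unique. The map $\delta_1:W_1\to\Gamma^*$ deletes the idle blocks, replaces $p\sigma q$ by $\sigma$, and keeps $y$ and $\bar y$.

**Lemma 4**

1. *If $K\subseteq\Gamma^*$ is a Boolean combination of languages accepted by guarded automata, then $\delta_1^{-1}(K)$ is recognized by a monoid in* **O**.
2. *For every monotone automaton $\mathcal A$ over $A$ there are a guarded automaton $\mathcal B$ over $\Gamma$ and a homomorphism $\theta_1:\Gamma^*\to W_1$ with $\delta_1(\theta_1(u))=u$ for all $u$, such that nonempty words which are equivalent in $\mathcal B$ have images which are equivalent in $\mathcal A$. The image of every letter contains all letters of $A\setminus\{y,\bar y\}$.*

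*Proof:* (1) We first show that $W_1$ is recognized by a monoid in **O**. Consider the words which are products of $y$, $\bar y$, and triples $p'\gamma q'$, where $p'$ is $p$ or some $p_x$, where $\gamma\in\Sigma$, and where $q'$ is $q$ or some $q_x$. These words are described by conditions on the first letter, the last letter, and the factors of length two, so watchdogs can test this form. On such words, the watchdog $(\{p'\},\,A\setminus\{p',\gamma,q'\},\,\{q'\})$ detects the triple $p'\gamma q'$. Hence we can exclude all triples which are not blocks.

It remains to simulate a guarded automaton $\mathcal B$ on words in $W_1$. Let its chain be $\{1,\dots,n\}$, and fix a suitable orientation for each $x$. The new chain consists of the numbers $k+\varepsilon/3$ with $1\le k\le n$ and $\varepsilon\in\{-1,0,1\}$. The letters act on $k+\varepsilon/3$ as follows.

- Both $p$ and $q$ send it to $k$. The letters $y$ and $\bar y$ send it to the image of $k$ in $\mathcal B$.
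- The letter $p_x$ sends it to $k-1/3$ if the orientation for $x$ directs $k$ up, and to $k+1/3$ otherwise.
- A letter $\gamma\in\Sigma$ sends it to $k+2/3$ if $\gamma$ moves $k$ up in $\mathcal B$ and $\varepsilon\geq0$. It sends it to $k-2/3$ if $\gamma$ moves $k$ down in $\mathcal B$ and $\varepsilon\le0$. In all other cases the image is $k$.
- The letter $q_x$ fixes the integers. It sends the two numbers between $k$ and $k+1$ to $k$ if the orientation for $x$ directs this gap down, and to $k+1$ otherwise. The two extreme numbers go to $1$ and $n$.

All these maps preserve the order. For $\gamma\in\Sigma$ this holds because $\gamma$ cannot move both $k$ up and $k+1$ down in $\mathcal B$.

On the integers, $p\gamma q$ acts as $\gamma$ does in $\mathcal B$. If $\gamma$ fixes $k$ in $\mathcal B$, then so does every triple with middle letter $\gamma$. Suppose that $\gamma$ moves $k$, using the link $\Lambda$. Then $p_x\gamma q$ fixes $k$ if the point of $\Lambda$ guards $\Lambda$, and $p\gamma q_x$ fixes $k$ if the gap of $\Lambda$ guards $\Lambda$. The block $p_x\gamma q_x$ fixes $k$ in either case. By (G1)–(G3), all idle blocks fix all integers. Thus every $w\in W_1$ acts on the integers as $\delta_1(w)$ does in $\mathcal B$.

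(2) Consider the semigroup of maps in $\mathcal A$ generated by the idle blocks. Let $e$ be a product of idle blocks which contains each of them and which acts as an element of the minimal ideal of this semigroup. Let $C$ be the image of $e$. A block $\beta$ induces the map $k\mapsto k\beta e$ on $C$. By (1), this map is the identity if $\beta$ is idle. The proper blocks define a monotone automaton $\mathcal B$ over $\Gamma$ on $C$. Let $\theta_1$ send each letter to $e\beta e$, where $\beta$ is its proper block. For nonempty $u$, the word $\theta_1(u)$ acts as $e$ followed by the action of $u$ in $\mathcal B$.

We have to show that $\mathcal B$ is guarded. In the following, $k+1$ denotes the neighbor of $k$ in $C$, and products are evaluated in $\mathcal A$.

Every $\gamma\in\Sigma$ lies outside $T_1$ or outside $T_2$. Hence there is some $x$ such that $p_x\gamma q$, $p\gamma q_x$, and $p_x\gamma q_x$ are all idle. Since

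$$kp\gamma q_xe=k<k+1=(k+1)p_x\gamma q_xe,$$

we have $kp<(k+1)p_x$. Therefore $kp\gamma qe\le(k+1)p_x\gamma qe=k+1$. Symmetrically, $\gamma$ moves no point down by more than one step.

Now fix any $x$. We direct $k\in C$ up if $kp_x<kp$, and down otherwise. For the gap between $k$ and $k+1$, consider the following sets of points of $\mathcal A$:

$$V=\{j\mid jqe>k\},\qquad V_x=\{j\mid jq_xe>k\}.$$

Both are upward closed, so one contains the other. We direct the gap down if $V_x\subsetneq V$, and up otherwise.

Suppose that $\gamma$ uses the link above $k$ in $\mathcal B$, that is, $kp\gamma\in V$. If $k$ does not guard this link, then $kp_x\ge kp$, and so $kp_x\gamma\in V$. If the gap does not guard it, then $V\subseteq V_x$. In the first case $p_x\gamma q$ moves $k$, and in the second case $p\gamma q_x$ moves $k$. If both cases apply, then $p_x\gamma q_x$ moves $k$.

Suppose that $\gamma$ uses the link below $k+1$, that is, $(k+1)p\gamma\notin V$. If $k+1$ does not guard this link, then $(k+1)p_x<(k+1)p$, and so $(k+1)p_x\gamma\notin V$. If the gap does not guard it, then $V_x\subseteq V$. We obtain the same three conclusions for $k+1$.

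Idle blocks move no point of $C$. Hence (G1)–(G3) hold. □

For the second layer, let $W_2=(\Sigma\cup y^+\bar y)^*$. The map $\delta_2:W_2\to(\Sigma\cup\{z\})^*$ keeps the letters of $\Sigma$ and treats each factor $y^m\bar y$ of the defining factorization as follows: it is deleted if $m=1$, and it is replaced by $z$ if $m\ge2$.

**Lemma 5**

1. *If $K\subseteq(\Sigma\cup\{z\})^*$ is a Boolean combination of languages accepted by simple automata, then $\delta_2^{-1}(K)$ is a Boolean combination of languages accepted by guarded automata over $\Gamma$.*
2. *For every guarded automaton $\mathcal B$ over $\Gamma$ there are an admissible automaton $\mathcal C$ and a homomorphism $\theta_2:(\Sigma\cup\{z\})^*\to W_2$ such that nonempty words which are equivalent in $\mathcal C$ have images which are equivalent in $\mathcal B$. The word $\delta_2(\theta_2(u))$ is obtained from $u$ by replacing $z$ by a positive power of $z$.*

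*Proof:* (1) The watchdog $(\{y\},\{\bar y\},\Sigma)$ with start $0$ and final set $\{0\}$ checks that every $y$ is followed by $y$ or $\bar y$. The watchdog $(\Sigma\cup\{\bar y\},\{y\},\{\bar y\})$ with start $1$ and final set $\{0,1\}$ checks that every $\bar y$ is preceded by $y$. Both are guarded by Lemma 2(1), and together they define $W_2$.

Consider a simple automaton on $\{1,\dots,n\}$. We extend its chain to $\{1-n,\dots,2n\}$ and let $\Sigma$ fix the new points. The result is still guarded. For $1\le k\le n$ we set

$$ky=\begin{cases}k-n&\text{if }kz=1,\\ k+n&\text{if }kz=n,\\ k&\text{otherwise.}\end{cases}$$

The letter $y$ sends the new points below $1$ to $1-n$ and those above $n$ to $2n$. Let $j\bar y$ be the least $k\in\{1,\dots,n\}$ with $ky\ge j$. Both maps preserve the order, and $y$ is injective on $\{1,\dots,n\}$. On this set, $y\bar y$ acts as the identity, and $y^m\bar y$ acts as $z$ for $m\ge2$. Thus the new automaton simulates the old one on $W_2$.

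(2) Choose $\omega\geq 1$ such that all $\omega$-th powers are idempotent in $\mathcal B$, and let $e=(y\bar y)^\omega$. We set $\theta_2(\sigma)=e\sigma e$ for $\sigma\in\Sigma$ and $\theta_2(z)=(eye)^\omega$. These words define an automaton $\mathcal C$ on the image $C$ of $e$, in which $z$ acts as an idempotent. It remains to verify that $\mathcal C$ is guarded and satisfies (Z). In the following, $k\pm1$ refers to the chain of $\mathcal B$.

Suppose that $\sigma$ moves $k$ up in $\mathcal C$. Then $k\sigma=k+1$ in $\mathcal B$ and $(k+1)e>k$. By monotonicity, $(k+1)e$ is the next point of $C$ after $k$. The situation for moves down is symmetric. Hence $\sigma$ moves points of $\mathcal C$ by at most one step, and every move in $\mathcal C$ comes from a move in the same direction in $\mathcal B$.

If the gap between consecutive points $k<k'$ of $C$ is open in $\mathcal C$, then $(k+1)e=k'$ and $(k'-1)e=k$. This forces $k'=k+1$, so open gaps of $\mathcal C$ are gaps of $\mathcal B$. Given an orientation of $\mathcal B$, we keep it on the points and on the open gaps of $\mathcal C$. Every other gap has at most one link which is used by letters of $\Sigma$, and we direct it towards that link if there is one. This preserves (G1)–(G3).

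Finally, let $k$ be two-sided in $\mathcal C$. Then $(k-1)e<k<(k+1)e$, so $k$ is the only point which $e$ sends to $k$. By aperiodicity, $y\bar y$ fixes $C$ pointwise, so $y$ is injective on $C$. Hence $ye$ sends at most one point of $C$ to $k$. Suppose $j(ye)^\omega=k$ for some $j\in C$. By aperiodicity, $ye$ fixes $k$. Going backwards through $j,\ j(ye),\ \dots,\ j(ye)^\omega$, we see that all these points equal $k$. □

For $K\subseteq(\Sigma\cup\{z\})^*$ we let $\widehat K=\delta_1^{-1}(\delta_2^{-1}(K))$. Both decodings are computed by finite transducers. If $K$ is regular, then $\widehat K$ is effectively regular. Combining the two lemmas, with $\theta=\theta_1\circ\theta_2$, gives the following.

**Proposition 1** *Let $K\subseteq(\Sigma\cup\{z\})^*$ be such that replacing $z$ by $zz$ does not affect membership in $K$.*

1. *If $K$ is a Boolean combination of languages accepted by simple automata, then $\widehat K$ is recognized by a monoid in* **O**.
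2. *For every monotone automaton $\mathcal A$ over $A$ there are an admissible automaton $\mathcal C$ and a homomorphism $\theta:(\Sigma\cup\{z\})^*\to A^*$ with $\theta^{-1}(\widehat K)=K$, such that nonempty words which are equivalent in $\mathcal C$ have images which are equivalent in $\mathcal A$. Moreover, $\theta(z)$ contains all letters of $A$.* □

## 5 The Language of a Program

Fix a program. We write a pair $(m,m')\in\mathbb N^2$ on tape $i$ as

$$X_i(m,m')=c_i^{3m}\,t_i^2\,d_i^{3m'+1}.$$

A *round* for a quadruple $(r,s,r',s')$ is a word

$$(c_2^{3r'}c_1^{3r})^{\ell}\;c_2^{3s'}c_1^{3s}\;t_2^2t_1^2\;(d_2^{3r'}d_1^{3r})^{\ell'}\;d_2^{3s'+1}d_1^{3s+1}\;z\qquad(\ell,\ell'\in\mathbb N).$$

It writes $(r\ell+s,\,r\ell'+s)$ on tape 1 and $(r'\ell+s',\,r'\ell'+s')$ on tape 2. Let $Q_0$ be the set of rounds for $(1,0,1,0)$, and let $Q_1$ be the set of rounds for the instructions of the program. The *segments* of *phase* 0 and of phase 1 form the regular languages

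$$\begin{aligned}S_0&=\#z\;Q_0^*\;X_2(n_*,n_*)\,X_1(n_*,n_*)\,z,\\ S_1&=\#z\;X_2(n_0,n_0)\,z\;Q_1^*\;X_1(n_*,n_*)\,z.\end{aligned}$$

A segment of phase 0 writes the same sequence of pairs on both tapes, and this sequence ends with $(n_*,n_*)$. A segment of phase 1 writes sequences of the form

$$\begin{aligned}&Y_1,\ \dots,\ Y_m,\ (n_*,n_*)&&\text{on tape 1,}\\ &(n_0,n_0),\ g(Y_1),\ \dots,\ g(Y_m)&&\text{on tape 2,}\end{aligned}\tag{2}$$

where $g$ is applied to both components. In every segment, the first tape letter is $\#$ and the last tape letter belongs to $T_1$.

Take disjoint nondeterministic automata for $S_0$ and $S_1$, each with one initial state without incoming transitions and one final state without outgoing transitions. Merge these four states into a single state, the *hub*. Then split every transition into two, the first with the empty label and the second with the original label. We let $B$ be the set of transitions of the resulting graph, and we write $h(b)$ for the label of $b\in B$. No transition is a loop, and consecutive transitions never have the same nonempty label.

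A *run* is a word $b_1h_1\cdots b_mh_m$, where $b_1\cdots b_m$ is a nonempty path from the hub to the hub which avoids the hub in between. Here $h_j=h(b_j)$, except that $h_j$ may be any word in $z^+$ if $h(b_j)=z$. The labels of a run spell a segment, and its transitions determine a phase. Let $H$ be the set of nonempty products of runs. Every word in $H$ ends with $z$.

A word over $\Sigma\cup\{z\}$ is *well-formed* if it satisfies the following conditions:

- **(W1)** Deleting the anchors yields a word in $H$.
- **(W2)** Each of $a_1$ and $a_2$ occurs exactly once, in this order, and only $z$'s occur between them.
- **(W3)** Some letter of $T_1$ occurs after $a_1$, and the first such letter is $\#$.

The run containing this occurrence of $\#$ is the *selected run*. No tape letter occurs between the anchors and this occurrence, because the last tape letter of every run is in $T_1$. We define

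$$K=\{w\mid w\text{ is well-formed and its selected run has phase }1\}.$$

The language $K$ is effectively regular, and replacing $z$ by $zz$ does not affect membership in $K$.

**Lemma 6** *The set of well-formed words is a Boolean combination of languages accepted by simple automata.*

*Proof:* For (W1) we use three kinds of watchdogs. For $b\in B$, let $B'$ be the set of transitions ending in the source of $b$, and consider $(B\setminus B',\,B',\,\{b\})$. If the source of $b$ is the hub, we use start $0$ and final set $\{0\}$. Otherwise we use start $1$ and final set $\{0,1\}$. Together, these watchdogs check that the letters from $B$ form a closed path at the hub.

For $\gamma\in T_1\cup T_2\cup\{z\}$ let $B_\gamma=\{b\mid h(b)=\gamma\}$. The watchdog $(B_\gamma,\,\{\gamma\},\,B\setminus B_\gamma)$ with start $0$ and final set $\{0\}$ checks that every letter of $B_\gamma$ is followed by $\gamma$ before the next letter of $B$.

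Next, let $U=(B\setminus B_\gamma)\cup(\{\gamma\}\setminus\{z\})$. The watchdog $(U,\,B_\gamma,\,\{\gamma\})$ with start $1$ and final set $\{0,1\}$ checks that $\gamma$ occurs only when the most recent letter of $B$ is in $B_\gamma$. For $\gamma\ne z$, it also checks that $\gamma$ occurs at most once there.

All these watchdogs are guarded by Lemma 2(2). They are simple because $z$ never moves $0$. Nonemptiness of the path follows from (W3).

Condition (W2) says that $a_1a_2$ is a scattered subword, whereas $a_1a_1$, $a_2a_2$, and $a_1\sigma a_2$ for $\sigma\in\Sigma$ are not. The usual automaton for a scattered subword is monotone, and it is simple by Lemma 2(1).

Given (W2), we test (W3) on the chain $-1<0<1$ with start $-1$ and final set $\{1\}$. The anchor $a_1$ moves $-1$ to $0$, the letter $\#$ moves $0$ to $1$, and the other letters of $T_1$ move $0$ to $-1$. This automaton is simple by Lemma 2(3). □

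## 6 Undecidability

We first show that a rejecting computation yields automata which determine the phase of the selected run.

**Lemma 7** *If the program rejects, then $K$ is a Boolean combination of languages accepted by simple automata.*

*Proof:* Let $n_0,\dots,n_t$ be the computation. These numbers are distinct, none of them is $n_*$, and $g(n_t)$ is undefined. Let $N$ be their maximum. For $0\le k\le t$ and $\varepsilon\in\{0,2\}$ we define

$$\lambda(m)=\begin{cases}1&\text{if }m\in\{n_0,\dots,n_{k-1}\},\\ \varepsilon&\text{if }m=n_k,\\0&\text{otherwise.}\end{cases}$$

The automaton $\mathcal T_i(k,\varepsilon)$ has the chain $\{-1,0,\dots,3N+3\}$. We write $\bot$ and $\top$ for its ends. Its moves are the following.

- The anchor $a_i$ moves $\bot$ to $0$.
- The letter $c_i$ moves every point other than $\bot,\top$ one step up, and $d_i$ moves every such point one step down.
- For $0\le m\le N$ and $0\le j<\lambda(m)$, the letter $t_i$ moves $3m+j$ one step up.
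- The letter $z$ sends all positive points to $\top$.

This automaton is simple by Lemma 2(3). Its *result* on a word is the point reached from $\bot$. On a well-formed word it rests in $\bot$ until $a_i$, and it then processes the pairs on tape $i$, starting with the selected run. If it subsequently reaches $\bot$ or $\top$, it stays there.

Consider the effect of $X_i(m,m')z$ on the point $0$. If $m>N$, it leads to $\top$. Otherwise it leads to $\bot$, $0$, or $\top$, according to whether

$$3(m-m')+\lambda(m)-1$$

is negative, zero, or positive. Let $P_k=\{(n_j,n_j)\mid j<k\}$. The pairs in $P_k$ lead back to $0$. The pair $(n_k,n_k)$ leads to $\bot$ for $\varepsilon=0$ and to $\top$ for $\varepsilon=2$. Every other pair leads to $\bot$ or $\top$, independently of $\varepsilon$. Thus the result is determined by the first pair on tape $i$ outside $P_k$.

We claim that a well-formed word is in $K$ if and only if $\mathcal T_1(k,\varepsilon)$ and $\mathcal T_2(k,\varepsilon)$ have different results for some $k$ and $\varepsilon$. Together with Lemma 6, this proves the lemma.

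If the selected run has phase 0, then it writes the same sequence on both tapes. This sequence contains $(n_*,n_*)\notin P_k$. Hence the results always agree.

Let the selected run have phase 1, with sequences as in (2), and let $Y_{m+1}=(n_*,n_*)$. Choose the least $k$ such that the first pair $Y_\mu$ outside $P_k$ is different from $(n_k,n_k)$. Such a $k\le t$ exists because $(n_t,n_t)$ is not among $Y_1,\dots,Y_{m+1}$.

We show that the first pair on tape 2 outside $P_k$ is $(n_k,n_k)$. This is clear for $k=0$. For $k>0$, the pairs $Y_1,\dots,Y_{\mu-1}$ lie in $P_k$. By minimality of $k$, they include $(n_{k-1},n_{k-1})$. Hence the first $\mu$ pairs on tape 2 lie in $P_k\cup\{(n_k,n_k)\}$, and they include $(n_k,n_k)$.

Consequently, the result of $\mathcal T_2(k,\varepsilon)$ depends on $\varepsilon$, while the result of $\mathcal T_1(k,\varepsilon)$ does not. For one choice of $\varepsilon$, the two results differ. □

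If the program accepts, then not even admissible automata can determine the phase.

**Lemma 8** *Suppose that the program accepts. There are runs $w_0$ of phase 0 and $w_1$ of phase 1 with the following property. For every admissible automaton there is $f_0\in H$ such that, for every $f\in f_0^+$, the words*

$$u_0=f\,a_1z\,a_2z\,w_0\,f\qquad\text{and}\qquad u_1=f\,a_1z\,a_2z\,w_1\,f$$

*are equivalent in this automaton. Moreover, $u_0\notin K$ and $u_1\in K$.*

*Proof:* Let $n_0,\dots,n_t=n_*$ be the computation. In each phase there is a run which writes $(n_0,n_0),\dots,(n_t,n_t)$ on both tapes. Call these runs $w_0$ and $w_1$. For $i\in\{1,2\}$, their projections onto $T_i\cup\{z\}$ agree up to repetitions of $z$. For every $f\in H$, the words $u_0$ and $u_1$ are well-formed, and their selected runs are $w_0$ and $w_1$. This gives the last statement.

Consider an admissible automaton. Choose $f_0\in H$ acting as an element of the minimal ideal of the semigroup of maps induced by $H$, and let $f\in f_0^+$. By (1), the words $fwf$ and $f$ are equivalent for all $w\in H$.

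Call a point a *barrier* if no letter of $\Sigma\cup\{z\}$ moves it down, or if no such letter moves it up. A point which is fixed by $z$ and is not two-sided is a barrier. We claim that

$$kvf=kv'f\quad\text{for every barrier }k\text{ and all suffixes }v,v'\text{ of words in }H.\tag{3}$$

By symmetry, assume that no letter moves $k$ down. Then no word does. Choose $u$ with $uv\in H$. From $k\le kv'fu$ we get $kvf\le kv'f(uv)f=kv'f$. Exchanging $v$ and $v'$ proves (3).

Now let $s$ be any point, and set

$$j=sf,\qquad j'=ja_1z,\qquad k_1=j'a_2z.$$

All three points are fixed by $z$. We have to show $k_1w_0f=k_1w_1f$. If $k_1$ is not two-sided, this follows from (3). If $k_1=j$, then both sides equal $sf$. So let $k_1$ be two-sided and $k_1\neq j$.

By (Z) we have $j'a_2=k_1$. If $j'=k_1$, then (Z) also gives $ja_1=k_1$. In either case there are an anchor $a_i$ and a point $k_0\ne k_1$ with $k_0z=k_0$ and $k_0a_i=k_1$. After reversing the chain if necessary, $k_1$ is the next point above $k_0$. By Lemma 3(1), the point $k_0$ is a barrier.

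The gap between $k_0$ and $k_1$ is open. Let $k_0<k_1<\dots<k_\ell$ be the longest sequence of consecutive points such that all gaps between them are open, and let $Z=\{k_1,\dots,k_\ell\}$. By Lemma 3(2), only letters in $T_i\cup\{z\}$ move points of $Z$.

Next we show that if a letter sends a point of $Z$ to a point $k\notin Z$, then $k$ is a barrier. If the letter is $z$, then $k$ is fixed by $z$, and it is not two-sided by (Z). If the letter is in $\Sigma$, then $k=k_0$ or $k=k_\ell+1$. Only the latter case remains. Here $k_\ell$ is moved up by a letter of $\Sigma$, so all points of $Z$ are two-sided. By maximality of $\ell$, no letter of $\Sigma$ moves $k$ down. Moreover, $kz\ge k_1z=k_1$, and $kz\notin Z$ by (Z). Thus $kz\ge k$, and $k$ is a barrier.

Finally, read $w_0$ and $w_1$ starting from $k_1$. While inside $Z$, the current point depends only on the projection onto $T_i\cup\{z\}$, and repetitions of $z$ have no effect. So there are two possibilities. Either both words stay inside $Z$ and end in the same point, or both first leave $Z$ at the same barrier. In the first case $k_1w_0=k_1w_1$. In the second case we apply (3) to the unread suffixes of $w_0$ and $w_1$. In both cases $k_1w_0f=k_1w_1f$. □

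We can now prove the main result.

**Theorem 1** *It is undecidable whether a given finite monoid belongs to* **O**.

*Proof:* From a program we can compute the syntactic monoid $M$ of $\widehat K$. If the program rejects, then $M\in\mathbf O$ by Lemma 7 and Proposition 1(1).

Suppose that the program accepts and $M\in\mathbf O$. Then $\widehat K$ is recognized by some $O_n$. This yields a monotone automaton $\mathcal A$ such that membership in $\widehat K$ depends only on the map induced in $\mathcal A$. Let $\mathcal C$ and $\theta$ be given by Proposition 1(2). By Lemma 8 there are words $u_0\notin K$ and $u_1\in K$ which are equivalent in $\mathcal C$. Then $\theta(u_0)\notin\widehat K$ and $\theta(u_1)\in\widehat K$ are equivalent in $\mathcal A$, a contradiction.

Hence $M\in\mathbf O$ for all rejecting programs and for no accepting program. The theorem follows from Lemma 1. □

A monoid which divides $O_n$ as a semigroup also divides it as a monoid, since we may adjoin the identity map. Therefore, Theorem 1 also holds for the variety of finite semigroups generated by the $O_n$. In terms of languages, we have shown the following.

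**Corollary 1** *It is undecidable whether a given regular language is a Boolean combination of languages accepted by monotone automata.* □

## 7 Applications

We give two applications. The first one extends Theorem 1 to an interval of classes above **O**. The second one concerns identities and the size of the chains.

### 7.1 Partial Maps and Joins

A partial automaton can reject by becoming undefined, and this escapes the restrictions of Section 4. We remove this advantage by allowing an arbitrary prefix.

**Theorem 2** *Every class $\mathbf C$ of finite monoids with $\mathbf O\subseteq\mathbf C\subseteq\mathbf{PO}\vee\mathbf{DA}$ has an undecidable membership problem.*

*Proof:* Given a program, let $A'=A\cup\{\rho\}$ for a new letter $\rho$, and let $L=A'^*\rho\,\widehat K$. By Lemma 1, it suffices to show that the syntactic monoid of $L$ is in **O** if the program rejects, and that it is outside $\mathbf{PO}\vee\mathbf{DA}$ if the program accepts.

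Suppose that the program rejects. Then membership in $\widehat K$ is determined by the map induced in some monotone automaton $\mathcal A$. For each point $k$ of $\mathcal A$, we form a copy of $\mathcal A$ in which $\rho$ acts as the constant map with value $k$. These copies determine the map induced by the suffix after the last $\rho$. An automaton with two points tests whether $\rho$ occurs. Hence $L$ is recognized by a monoid in **O**.

Suppose that the program accepts and that $L$ is recognized by a monoid in $\mathbf{PO}\vee\mathbf{DA}$. Then $L$ is recognized by a homomorphism $(\varphi,\psi):A'^*\to PO_n\times N$ with $N\in\mathbf{DA}$. Every partial order-preserving map on a chain extends to a total one. Extending the maps $\varphi(a)$ for $a\in A$ gives a monotone automaton $\mathcal A$.

Let $\theta$ and $\mathcal C$ be given by Proposition 1(2). We apply Lemma 8 to $\mathcal C$, choosing the power $f$ such that $\psi(\theta(f))$ is idempotent. The words $v_0=\theta(u_0)\notin\widehat K$ and $v_1=\theta(u_1)\in\widehat K$ are equivalent in $\mathcal A$. Since $\theta(f)$ contains all letters of $A$, we also have $\psi(v_0)=\psi(\theta(f))=\psi(v_1)$.

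Choose $e\in A'^*$ such that $\varphi(e)$ is in the minimal ideal of $\varphi(A'^*)$. By (1), for every word $w$, the partial maps $\varphi(ew)$ and $\varphi(e)$ have the same domain. Wherever $\varphi(v_0)$ and $\varphi(v_1)$ are defined, they agree with the corresponding total maps of $\mathcal A$. Thus $\varphi(e\rho v_0)=\varphi(e\rho v_1)$. These two words also have the same image under $\psi$, but only the second one is in $L$. This is a contradiction. □

**Corollary 3** *The variety* **PO** *is undecidable. For every variety $\mathbf V\subseteq\mathbf{DA}$, the joins $\mathbf O\vee\mathbf V$ and $\mathbf{PO}\vee\mathbf V$ are undecidable. In particular, this holds if $\mathbf V$ is a corner, an intersection level, or a join level of the Trotter-Weil hierarchy.* □

### 7.2 Identities and Bounds

Each join level of the Trotter-Weil hierarchy is defined by one identity of omega-terms [10]. By the theorem of Repnitskii and Volkov [14], finitely many identities do not suffice for **O**. An effectively given infinite family does not suffice either.

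**Corollary 4** *Neither* **O** *nor* **PO** *is defined by a recursively enumerable set of identities of omega-terms. Moreover, there is no computable function $\nu$ such that every $M\in\mathbf O$ divides $O_{\nu(|M|)}$.*

*Proof:* Membership in **O** is semi-decidable, by testing for $n=1,2,\dots$ whether the given monoid divides $O_n$. The same applies to **PO**. A recursively enumerable set of defining identities would make non-membership semi-decidable, contradicting Theorem 2. A computable bound $\nu$ would reduce membership in **O** to a single division test, contradicting Theorem 1. □
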